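\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thrm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathcal P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}

\title{Equidistribution of Eisenstein series on arbitrary geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the asymptotic mass of the Eisenstein series $E(z,1/2+it)$ on every geodesic segment of the modular surface. Young did this for geodesics that run into the cusp. The density of the mass agrees with its density on the surface unless the geodesic is closed or has both ends in the cusp. In those cases it is multiplied by an explicit arithmetic factor.
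\end{abstract}
\maketitle

\section{Introduction}
How the mass of a highly excited eigenfunction spreads out is one of the central questions of quantum chaos. Let $\Gamma=\mathrm{PSL}_2(\Z)$. On $\Gamma\backslash\HH$ the Hecke--Maass cusp forms equidistribute, by Lindenstrauss \cite{Li} and Soundararajan \cite{So}. For the continuous spectrum, the theorem of Luo and Sarnak \cite{LS} gives
\begin{equation}\label{LS}
\int_A|E(z,1/2+it)|^2\,d\mu(z)\sim\frac6\pi\,\mu(A)\log t,\qquad t\to\infty,
\end{equation}
for compact Jordan measurable sets $A$ of positive area.

The \emph{restricted} quantum unique ergodicity problem asks whether such a statement survives when $A$ is replaced by a curve. On compact ergodic manifolds, Toth and Zelditch \cite{TZ} and Dyatlov and Zworski \cite{DZ} showed that it does for a density one subsequence of eigenfunctions, if the curve satisfies an asymmetry condition. Much less is known without passing to a subsequence. Young \cite{Y1,Y2} solved the problem for Eisenstein series on the vertical geodesics $\Re z=x$. He obtained an asymptotic formula with error $O((\log t)^{35/36+\epsilon})$, and discovered a second main term when $x$ is very close to a rational number. His proof starts from the Fourier expansion at the endpoint $\infty$, so it needs the geodesic to run into the cusp. As far as we know, no asymptotic formula was available on any other geodesic, including the closed ones. Here we treat all geodesics.

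Call a geodesic $\mm\subset\HH$ a \emph{mirror} if it has an equation $a|z|^2+b\Re z+c=0$ with coprime integers $a,b,c$. Put $D=b^2-4ac$. The mirror joins two cusps if $D$ is a square. Otherwise it covers a closed geodesic, and every closed geodesic arises in this way. Reflection in $\mm$ is given by $z\mapsto M\bar z$, where $M$ is a primitive integer matrix of trace $0$, unique up to sign. Its determinant is $-n$, where $n=D$ for odd $D$ and $n=D/4$ for even $D$. We call $n$ the \emph{degree} of $\mm$.

Let $\tau_{it}(m)=\sum_{ab=m}(a/b)^{it}$, which is $0$ if $m$ is not an integer. Define the real numbers $\beta_n(t)$, multiplicative in $n$, by
\begin{equation}\label{beta}
\beta_{p^a}(t)=\frac{p^{1-a/2}}{p+1}\Big(\tau_{it}(p^a)-\frac{\tau_{it}(p^{a-2})}{p}\Big),\qquad a\ge1.
\end{equation}
We write $d$ for the hyperbolic distance and $J_0$ for the Bessel function.

\begin{thrm}\label{main}
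Let $\Omega\subset\SL_2(\R)$ be compact and let $\psi\in C_c^\infty(-1,1)$. For $g\in\Omega$ consider the unit speed geodesic $z(\sigma)=g(ie^\sigma)$. If $t$ is large, there is at most one mirror $\mm$, of degree $n$ say, with
\begin{equation}\label{near}
n\le\log t,\qquad \max_{|\sigma|\le1}d(z(\sigma),\mm)\le\frac{\log t}{t}.
\end{equation}
Put $b(\sigma)=\beta_n(t)J_0\big(2t\,d(z(\sigma),\mm)\big)$ if this mirror exists, and $b(\sigma)=0$ otherwise. Then, uniformly for $g\in\Omega$,
\[
\int\psi(\sigma)|E(z(\sigma),1/2+it)|^2d\sigma=\frac6\pi\log t\int\psi(\sigma)\big(1+b(\sigma)\big)d\sigma+O\big((\log t)^{19/20}\big).
\]
\end{thrm}

For a fixed geodesic this gives a complete classification. We denote arc length by $\ell$.

\begin{cor}\label{fixed}
Let $I$ be a compact segment of positive length on a geodesic $\mathcal G$. As $t\to\infty$,
\[
\frac{\pi}{6\,\ell(I)\log t}\int_I|E(z,1/2+it)|^2d\ell=
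\begin{cases}1+o(1),&\mathcal G\text{ not a mirror},\\
1+\beta_n(t)+o(1),&\mathcal G\text{ a mirror of degree }n.\end{cases}
\]
For a mirror the left side tends to $2$ if $n=1$, and has no limit if $n>1$. Thus the analogue of \eqref{LS} holds on $I$ if and only if $\mathcal G$ is not a mirror.
\end{cor}

In particular the analogue of \eqref{LS} fails on every closed geodesic. For example, on the one of discriminant $5$ the density is multiplied by $1+\frac{\sqrt5}{3}\cos(t\log5)$. The order of magnitude, however, is always the same.

\begin{cor}\label{order}
Let $\mathcal K\subset\HH$ be compact and $\ell_0>0$. For large $t$ we have
\[
\int_I|E(z,1/2+it)|^2d\ell\asymp\log t,
\]
uniformly over all geodesic segments $I\subset\mathcal K$ of length $\ell_0$.
\end{cor}

\begin{remark}
Suppose that $2x=a/q+\theta$ with $(a,q)=1$ and $\theta$ small. The mirror $\Re z=a/(2q)$ has degree $q^2$, and $2d(x+iy,\mm)\sim|\theta|/y$. So on vertical geodesics Theorem \ref{main} has the shape of \cite[Theorem 1.1]{Y2}, with a smaller error term and with $\beta_{q^2}(t)$ as Young's finite Euler product. For a prime $p$ it equals $(1+2\cos(2t\log p)-p^{-1})/(p+1)$. (The example in the introduction of the arXiv version of \cite{Y2} prints $t\log p$ for $2t\log p$.)
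\end{remark}

\begin{remark}
We work with sums over lattice vectors instead of Fourier coefficients. The proof has three main steps.
\begin{enumerate}[(i)]
\item Vinogradov's estimate gives cancellation among the primitive vectors in a thin sector, outside a small set of directions.
\item Pairs of vectors of length about $\sqrt t$ with small determinant are treated by the method of Duke, Friedlander and Iwaniec \cite{DFI1,DFI2}. Its relevance in the vertical case was pointed out in \cite{Y2}, where the Vinogradov--Korobov bounds are also used.
\item If reflection in the geodesic sends many lattice directions very close to lattice directions, then the geodesic is very close to a mirror. We prove this by an elementary covering argument modelled on the linearization method of Dani and Margulis \cite{DM}.
\end{enumerate}
\end{remark}

\begin{remark}
Jakobson and Naud \cite{JN} proved a restriction theorem for Eisenstein series on Schottky surfaces whose limit set has dimension less than $1/2$. There the defining series converges absolutely on the critical line. For Hecke--Maass cusp forms, bounds for geodesic restrictions are given in \cite{GRS,Ma,AA}, and asymptotic formulas are conjectured in \cite{Y1,Y2}. Our method does not apply to cusp forms, nor to curves that are not geodesics.
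\end{remark}

\section{Proofs}
Throughout, $t$ is large and
\[
s=1/2+it,\qquad L=\log t,\qquad L_0=\log(t/\pi),\qquad \Delta=L^{9/10}.
\]
Implied constants may depend on $\Omega$ and $\psi$. We write $X\lessapprox Y$ or $X=O^*(Y)$ if $X\ll L^CY$ for an absolute constant $C$. A quantity is \emph{negligible} if it is $O_B(L^{-B})$ for every $B$. By linearity we may assume $\psi\ge0$. Norms and inner products of functions of $\sigma$ are taken in $L^2(\psi\,d\sigma)$.

The lattice $\Lambda=\Z^2g$ of row vectors has covolume $1$, and its nonzero vectors have length $\gg1$. Let $\PP$ be the set of its primitive vectors modulo sign. For $v=(a,b)g$ put $Q_z(v)=|az+b|^2/\Im z$. For $\Re\nu>1$,
\[
E(z,\nu)=\sum_{v\in\PP}Q_z(v)^{-\nu},\qquad Z(z,\nu):=\zeta(2\nu)E(z,\nu)=\frac12\sum_{0\ne v\in\Lambda}Q_z(v)^{-\nu}.
\]
The function $Z$ is holomorphic apart from a simple pole at $\nu=1$. It grows polynomially in vertical strips and satisfies
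\begin{equation}\label{fe}
Z(z,\nu)=\gamma(\nu)Z(z,1-\nu),\qquad \gamma(\nu)=\pi^{2\nu-1}\Gamma(1-\nu)/\Gamma(\nu).
\end{equation}
Let $\alpha=\alpha(v)\in\R/\pi\Z$ be the direction of $v$, and put $\kappa=\cos^2\alpha$. Primed letters refer to a second vector $v'$. Along our geodesic,
\[
Q_\sigma(v):=Q_{z(\sigma)}(v)=|v|^2q(\sigma,\kappa),\qquad q(\sigma,\kappa)=\kappa e^\sigma+(1-\kappa)e^{-\sigma}.
\]
Distinct elements of $\PP$ have $|\det(v,v')|\ge1$. Hence, for an arc $J$ of length $\omega$,
\begin{equation}\label{count}
\#\{v\in\PP:\ \alpha(v)\in J,\ |v|\le R\}\le1+\omega R^2.
\end{equation}

We quote four results. First, there is an absolute $c_0>0$ such that
\begin{equation}\label{vin}
\sum_{Y<m\le Y'}(m+u)^{-i\tau}\ll Y\exp\big(-c_0(\log Y)^3/L^2\big)
\end{equation}
for $0<u\le1$, $t\le\tau\le3t$, $1\le Y\le t^2$ and $Y'\le2Y$. For $Y\le\tau$ this is Vinogradov's estimate \cite[Theorem 2]{Fo}. For $Y>\tau$ the sum is $O(Y/\tau)$ by the Kusmin--Landau inequality.

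Second, by \cite[Theorem 8.29]{IK}, both $1/\zeta$ and $\zeta'/\zeta$ are $O(L^{7/10})$ on the disc of radius $L^{-7/10}$ about $2s$. So $\zeta(\nu)/\zeta(2s)\ll1$ on this disc, and Cauchy's formula gives
\begin{equation}\label{vk}
\zeta(2s)^{-1}\ll L^{7/10},\qquad \zeta^{(j)}(2s)/\zeta(2s)\ll_jL^{7j/10}.
\end{equation}

Third, let $l\ne0$ be an integer, and let $\xi$, $\xi'$ be sequences supported on $[Y/2,Y]$, $[Y'/2,Y']$. The main result of \cite{DFI2} is
\begin{equation}\label{dfi}
\sum_{(p,p')=1}\xi_p\,\xi'_{p'}\,e^{2\pi il\overline{p'}/p}\ll_\epsilon\|\xi\|_2\|\xi'\|_2\,(|l|+YY')^{3/8}(Y+Y')^{11/48+\epsilon},
\end{equation}
where $p,p'$ run over integers and $\overline{p'}$ is the inverse of $p'$ modulo $p$.

Fourth, let $\Phi(\alpha)=\sum_{|k|\le2}\phi_ke^{2ik\alpha}$, let $I$ be an interval, and let $I'\subset I$ have positive measure. The Tur\'an--Nazarov inequality \cite{Na} gives
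\begin{equation}\label{tn}
\sup_I|\Phi|\ll(|I|/|I'|)^4\sup_{I'}|\Phi|.
\end{equation}

\subsection{The approximate functional equation}
A \emph{weight} is a smooth function $w(u)$, possibly depending on $t$, with $w^{(j)}\ll_j1$ for all $j\ge0$. It has \emph{size} $N$ if it is supported in $|u-\log N|\le1$. For $w$ vanishing at large $u$, and a function $\chi$ of the direction, put
\[
\Psi[w,\chi](\sigma)=\sum_{v\in\PP}\chi(\alpha(v))\,Q_\sigma(v)^{-s}w(\log Q_\sigma(v)),\qquad\Psi[w]=\Psi[w,1].
\]
Let $Z[w]$ be defined like $\Psi[w]$, but with the sum over all nonzero vectors modulo sign. Then
\[
Z[w]=\Psi[w^\sharp],\qquad w^\sharp(u)=\sum_{m\ge1}m^{-2s}w(u+2\log m).
\]
Since $Q_\sigma(v)\gg1$, only a range $u\ge-C$ enters these sums. All statements about $w^\sharp$ refer to this range.

\begin{lem}\label{voronoi}
Let $w$ be a real weight that vanishes for large $u$, with $w'$ supported in $[u_0,2L]$, where $u_0\ge0$. Put $w^*(u)=w(2L_0-u)-w(-\infty)$. Then for $|\sigma|\le1$,
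\[
Z[w](\sigma)=w(-\infty)Z(z(\sigma),s)+\gamma(s)\overline{Z[w^*](\sigma)}+O(Le^{-u_0/2}).
\]
\end{lem}
\begin{proof}
Put $\hat w(\nu)=-\nu^{-1}\int w'(u)e^{\nu u}du$. The integral $\frac1{2\pi i}\int_{(a)}\hat w(\nu)e^{-\nu u}d\nu$ equals $w(u)$ for $a>0$ and $w(u)-w(-\infty)$ for $a<0$. Hence
\[
Z[w](\sigma)=\frac1{2\pi i}\int_{(1)}Z(z(\sigma),s+\nu)\hat w(\nu)\,d\nu.
\]
Move the contour to $\Re\nu=-1/2-1/L$. The pole at $0$ gives the first term. The pole at $1-s$ gives $O(t^{-2})$, by partial integration in $\hat w$.

On the new line we apply \eqref{fe}. The series for $Z(z(\sigma),\bar s-\nu)$ converges absolutely and is $O(L)$, while $\hat w(\nu)\ll e^{-u_0/2}|\nu|^{-5}$. Also
\[
\gamma(s+\nu)=\gamma(s)e^{-2L_0\nu}+O(|\nu|^3).
\]
Indeed, for $|\nu|\le\sqrt t$ the main term has size $\asymp t$, and Stirling's formula gives a relative error $O(|\nu|^2/t)$. For larger $|\nu|$ each term is $O(|\nu|^3)$. Integrating term by term proves the lemma.
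\end{proof}

\begin{lem}\label{sharp}
\begin{enumerate}[(a)]
\item If $w$ is a weight of size $N\ll t^2$, then $w^\sharp$ is a weight. It vanishes for $u>\log N+1$. It is negligible, with all its derivatives, for $u\le\log N-\Delta/2$.
\item Suppose that $w^{(j)}\ll_j\Delta^{-j}$ for all $j\ge0$ and that $w(u)=0$ for $u>2L$. Then $w^\sharp/\zeta(2s)$ is a weight. On any interval where $w$ is constant, $w^\sharp/\zeta(2s)-w$ is negligible with all its derivatives.
\end{enumerate}
\end{lem}
\begin{proof}
Note that $\sharp$ commutes with differentiation. In (a) the sum is over $m\asymp(Ne^{-u})^{1/2}$, so it is bounded. If $u\le\log N-\Delta/2$, then $m\gg e^{\Delta/4}$, and we use \eqref{vin} with partial summation.

In (b) the terms with $\log m>L^{7/10}$ are negligible by \eqref{vin}. The same truncation gives $\zeta^{(j)}(2s)$ with negligible error, by \eqref{vin} for $m\le t^2$ and Euler--Maclaurin summation beyond. Expanding $w(u+2\log m)$ by Taylor's formula in the remaining terms, we find for each fixed $k$ that
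\[
w^\sharp(u)=\sum_{j<k}\frac{(-2)^j}{j!}\,w^{(j)}(u)\,\zeta^{(j)}(2s)+O(L^{1-k/5}).
\]
The claims follow from \eqref{vk}.
\end{proof}

Fix a smooth real function $V_0$ with $V_0(x)=1$ for $x\le-1$ and $V_0(x)+V_0(-x)=1$. Put
\[
V(u)=V_0\Big(\frac{u-L_0}{\Delta}\Big),\qquad V_1(u)=V(u+3\Delta)-V_0\Big(\frac{u-3\Delta}{\Delta}\Big).
\]
Then $V^*=-V$. The function $V_1$ is supported in $[2\Delta,L_0-2\Delta]$ and equals $1$ on $[4\Delta,L_0-4\Delta]$. Define
\[
F=Z[V]/\zeta(2s),\qquad F_1=Z[V_1]/\zeta(2s),\qquad \phi=\gamma(s)\overline{\zeta(2s)}/\zeta(2s).
\]
We have $|\phi|=1$, and Lemma \ref{voronoi} gives
\begin{equation}\label{afe}
E(z(\sigma),s)=F(\sigma)+\phi\,\overline{F(\sigma)}+O(t^{-1/3}).
\end{equation}

\subsection{Short vectors and thin sectors}
For two weights $w,\tilde w$ put
\[
I(v,v')=\int\psi(\sigma)\,Q_\sigma(v)^{-s}Q_\sigma(v')^{-\bar s}\,w(\log Q_\sigma(v))\,\overline{\tilde w(\log Q_\sigma(v'))}\,d\sigma.
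\]
Write $\log q(\sigma,\kappa)-\log q(\sigma,\kappa')=(\kappa-\kappa')p(\sigma,\kappa,\kappa')$. The function $p$ is smooth, and $\partial_\sigma p\gg1$ because $\partial_\sigma\partial_\kappa\log q=2/q^2$. The oscillating factor in the integral is $e^{-i\eta p}$ with $\eta=t(\kappa-\kappa')$. Regarding $\eta$ as an independent variable and integrating by parts, we obtain
\begin{equation}\label{kernel}
I(v,v')=|v|^{-2s}|v'|^{-2\bar s}K\big(\log|v|,\log|v'|,\kappa,\kappa',t(\kappa-\kappa')\big),
\end{equation}
where $K$ and each of its partial derivatives are $O_B((1+|\eta|)^{-B})$ for all $B$.

This suggests the following partition. Let $T=\lceil t\rceil$, and cut $\R/\pi\Z$ into \emph{cells} at the points where $T\kappa\in\Z$. A cell has index $j\in\{0,\dots,T-1\}$ if $j\le T\kappa\le j+1$ on it. Each index belongs to two cells, exchanged by $\alpha\mapsto-\alpha$. A cell $J$ of index $j$ has length $\omega_J\asymp(t\min(j+1,T-j))^{-1/2}$. Therefore
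\begin{equation}\label{cells}
\begin{gathered}
t^{-1}\ll\omega_J\ll t^{-1/2},\qquad \omega_J^{-1}\asymp t\max_J|\sin2\alpha|,\\
\omega_{J'}\ll(1+|j-j'|)\,\omega_J,\qquad\sum_J\omega_J^2\ll L/t.
\end{gathered}
\end{equation}

\begin{lem}\label{short}
Let $\mathcal V,\mathcal V'\subset\PP$ consist of vectors with $|v|^2\ll te^{-\Delta}$. Then
\[
\sum_{v\in\mathcal V}\sum_{v'\in\mathcal V'}\frac{(1+t|\kappa-\kappa'|)^{-2}}{|v||v'|}\ll
\Big(\sum_{v\in\mathcal V}\frac1{|v|^2}+\frac L{e^\Delta}\Big)^{1/2}
\Big(\sum_{v\in\mathcal V'}\frac1{|v|^2}+\frac L{e^\Delta}\Big)^{1/2}.
\]
\end{lem}
\begin{proof}
Let $a_J$ be the sum of $1/|v|$ over the $v\in\mathcal V$ with direction in $J$, and define $a'_J$ likewise. By Cauchy--Schwarz the left side is $\ll(\sum a_J^2)^{1/2}(\sum a_J'^2)^{1/2}$. By \eqref{count}, the vectors other than the shortest one contribute $O(\omega_J(te^{-\Delta})^{1/2})$ to $a_J$. Now use the last bound in \eqref{cells}.
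\end{proof}

Call $v$ \emph{tangential} if its direction is within $L^{-10}$ of a coordinate axis. By \eqref{count},
\begin{equation}\label{tang}
\sum_{\substack{v\in\PP\text{ tangential}\\ e^\Delta\ll|v|^2\le t}}|v|^{-2}\ll L^{-9}.
\end{equation}

For longer vectors a cell contains many terms, and we need cancellation among them.

\begin{lem}\label{sector}
There are absolute constants $c_1,c_2>0$ with the following property. Let $\Delta/2\le\lambda\le L$, $R\ll t$ and $\omega_0R^2\ge e^\lambda$, and put
\[
P=\exp(c_1\lambda^3/L^2),\qquad H=\exp(c_2\lambda^9/L^8).
\]
There is a set $\mathcal B\subset\R/\pi\Z$, consisting of $O((\omega_0RP^2)^{-2})$ arcs of total length $O((\omega_0R^2P)^{-1})$, such that
\[
\sum_{v\in\PP,\ \alpha(v)\in J}f(v)|v|^{-2it}\ll\frac{\omega_JR^2}{H}
\]
for every cell $J\not\subset\mathcal B$ with $\omega_J\ge\omega_0$. Here $f$ is any $C^1$ function of $|v|$ and $\alpha\in J$ that is supported in $|v|\asymp R$ and satisfies
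\[
|f|+R|\partial_{|v|}f|+\omega_J|\partial_\alpha f|\ll1.
\]
\end{lem}
\begin{proof}
Let $\mathcal B$ be the union of the arcs of radius $CP/(R|e|)$ about $\alpha(e)$, over all $e\in\PP$ with $|e|\le C/(\omega_0RP^2)$, where $C$ is a large constant. The number and total length of these arcs are as claimed. We take $c_1$ small in terms of $c_0$, and then $c_2$ small in terms of $c_1$.

Put $\omega=\omega_J$ and $\mathcal A=\omega R^2$, so that $e^\lambda\le\mathcal A\ll t^{3/2}$. Rotate the coordinates $(x,y)$ so that $J$ becomes the sector $0\le\alpha\le\omega$. There $|v|^{-2it}=x^{-2it}(\cos\alpha)^{2it}$. Since $t\omega^2\ll1$, the last factor can be absorbed in $f$.

Use the Euclidean norm $\|(x,y)\|_J=|(x/R,y/(\omega R))|$. In this norm $f$ has bounded support and bounded gradient on the sector, and $\Lambda$ has covolume $1/\mathcal A$. Choose a reduced basis $e_i=(x_i,y_i)$, $i=1,2$, and put
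\[
X_i=1/\|e_i\|_J,\qquad Y_i=R/|x_i|\ \ge X_i.
\]
We order the basis so that $X_1\ge X_2$. Then $X_1X_2\asymp\mathcal A$, and the points $m_1e_1+m_2e_2$ in the support of $f$ have $m_i\ll X_i$.

At most one element of $\PP$ has $m_2=0$, and we discard it. We may then assume $X_2\gg1$. Remove the condition $(m_1,m_2)=1$ by M\"obius inversion. There are $O(\mathcal A/k^2)$ points with $m_2\ne0$ and $k\mid(m_1,m_2)$, so the divisors $k>H$ contribute $O(\mathcal A/H)$.

For $k\le H$ we sum along the $O(\mathcal A/X_i)$ lines parallel to $e_i$. On such a line $x=k|x_i|(m+u)$, where $0<u\le1$ and $m$ runs over at most two intervals of integers of size $\asymp Y_i/k$. The function $f$ has bounded variation there. If $H^2\le Y_i\le t^{7/4}$, then by \eqref{vin} the total contribution is
\begin{equation}\label{lines}
\ll H\mathcal A\,\frac{Y_i}{X_i}\exp\Big(-\frac{c_0(\log Y_i)^3}{10L^2}\Big).
\end{equation}
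There are three cases.

(i) Suppose that $X_2\ge P$. The angle between the vectors of a reduced basis lies in $[\pi/3,2\pi/3]$, so $Y_i\asymp X_i$ for at least one $i$. For this $i$ we have $P\le Y_i\ll\mathcal A$. Since $(\log P)^3/L^2=c_1^3\lambda^9/L^8$, the bound \eqref{lines} is $O(\mathcal A/H)$.

(ii) Suppose that $X_2<P$ and $Y_1\le\mathcal AP^2$. Then $X_1\gg\mathcal A/P$, so $Y_1/X_1\ll P^3$ and $\log Y_1\ge\lambda/2$. For $i=1$ the exponential in \eqref{lines} is at most $P^{-5}$, and we again get $O(\mathcal A/H)$.

(iii) Suppose that $X_2<P$ and $Y_1>\mathcal AP^2$. Then $|x_1|<1/(\omega RP^2)$ and $|y_1|\le\omega R/X_1\ll P/R=o(1)$. Since $|e_1|\gg1$, we have $|e_1|\asymp|x_1|$. Thus $|e_1|\ll1/(\omega_0RP^2)$, and every direction in $J$ is within $O(P/(R|e_1|))$ of $\alpha(e_1)$. This means that $J\subset\mathcal B$, which we excluded.
\end{proof}

We use the lemma as follows. Let $w,\tilde w$ have sizes $N,N'$, let $v'$ lie in a cell of index $j'$, and let $J$ be a cell of index $j$ with $N\omega_J\ge1$. By \eqref{count} and \eqref{kernel},
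\begin{equation}\label{cellsum}
\sum_{v\in\PP,\ \alpha(v)\in J}I(v,v')\ll_B(1+|j-j'|)^{-B}\,\omega_J\,(N/N')^{1/2}.
\end{equation}
By \eqref{cells} we have $\omega_J\,\partial_\alpha(t\kappa)\ll1$ on $J$. Hence, whenever Lemma \ref{sector} applies to $J$ with $R=\sqrt N$, the bound \eqref{cellsum} improves by a factor $H^{-1}$. This remains true if we insert a bounded factor $\chi(\alpha(v))$ with $\omega_J\chi'\ll1$.

\subsection{Contribution of the transition range}
The next lemma lets us discard the vectors near the cutoff $|v|^2=t/\pi$ in \eqref{afe}.

\begin{lem}\label{upper}
If a weight $w$ is supported in an interval of length $Y\ge1$ contained in $(-\infty,L+2\Delta]$, then $\|\Psi[w]\|^2\ll Y$.
\end{lem}
\begin{proof}
For weights supported in $u\le L-\Delta$ this follows from \eqref{kernel} and Lemma \ref{short}. So we may assume that $w$ is supported in $|u-L|\le2\Delta$. It is then a sum of $O(\Delta)$ weights of sizes $t^{1+o(1)}$.

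Let $\delta>0$ be a small absolute constant. Take a smooth partition of unity $1=\chi_0+\chi_1+\chi_2$ on $\R/\pi\Z$ with $\chi_i^{(k)}\ll_kt^{k\delta}$. Here $\chi_0$ is supported within $2t^{-\delta}$ of the axes, $\chi_1$ in $[t^{-\delta},\pi/2-t^{-\delta}]$, and $\chi_2$ in $[\pi/2+t^{-\delta},\pi-t^{-\delta}]$.

(i) \emph{Directions near the axes.} Let $w_N$ be one of the pieces of $w$, of size $N$. The cells meeting the support of $\chi_0$ have $\omega_J\gg t^{\delta-1}$. Summing \eqref{cellsum} over $v'$ with the help of \eqref{count} and \eqref{cells}, we see that the terms with $\alpha(v)\in J$ contribute $O(N\omega_J^2)$ to $\|\Psi[w_N,\chi_0]\|^2$.

Sort the cells into $O(L)$ classes $\omega_0\le\omega_J<2\omega_0$. Apply Lemma \ref{sector} to each class, with $R=\sqrt N$ and $\lambda=\delta L/3$. The cells of one class that lie in $\mathcal B$ contribute $\ll N\omega_0/(\omega_0NP)=1/P$. For the others we gain $H^{-1}$. Thus
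\[
\|\Psi[w_N,\chi_0]\|^2\ll\frac{NL}{tH}+\frac LP.
\]
Here $P$ and $H$ are fixed positive powers of $t$, so $\|\Psi[w,\chi_0]\|\ll1$.

(ii) \emph{The remaining directions.} Let $\chi=\chi_1$ or $\chi_2$. The terms $v=v'$ contribute $O(Y)$ to $\|\Psi[w,\chi]\|^2$. It suffices to show that, for any two pieces of sizes $N,N'$, the terms $v\ne v'$ contribute at most a fixed negative power of $t$.

Choose representatives $v,v'$ in the same quadrant and put $h=\det(v,v')\ne0$. We have
\begin{equation}\label{sines}
|\kappa-\kappa'|=|\sin(\alpha-\alpha')\sin(\alpha+\alpha')|,
\end{equation}
and here $|\sin(\alpha+\alpha')|\gg t^{-\delta}$. By \eqref{kernel} the terms with $|h|>t^{2\delta}$ contribute $O(1/t)$. So fix $0<|h|\le t^{2\delta}$.

Write $v=(a,b)g$ and $v'=(a',b')g$, so that $ab'-a'b=h$. After a smooth partition of unity in the direction of $(a,b)$, and a rotation of $\Z^2$, we may assume $|b|\le2a$. Then $a\asymp\sqrt N$ and $a'\asymp\sqrt{N'}$ are positive. Put $x=b/a$ and $x'=b'/a'=x+h/(aa')$. Note that $|v|=a|(1,x)g|$, that $|v'|=a'|(1,x')g|$, and that $t(x'-x)\ll t^{3\delta}$. Hence, by \eqref{kernel}, the summand has the form
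\[
(NN')^{-1/2}(a'/a)^{2it}\,G(\log a,\log a',b/a).
\]
Here $G$ is supported in a box of bounded size, and its derivatives of order $k$ are $O_k(t^{3\delta k})$.

Remove the primitivity conditions by M\"obius inversion, with divisors $d_1\mid(a,b)$ and $d_2\mid(a',b')$. Put $d_3=(a/d_1,a'/d_2)$. Then $h_1=h/(d_1d_2d_3)$ is an integer. Write $a=d_1d_3p$, $a'=d_2d_3p'$ and $b=d_1m$, so that $(p,p')=1$. The determinant equation determines $b'$, and it is soluble exactly when $m\equiv-h_1\overline{p'}\pmod p$.

Apply Poisson summation to $m$, and Fourier inversion to the first two variables of $G$. All three dual variables can be truncated at $t^{4\delta}$ with an error $O(1/t)$. The terms $v\ne v'$ are then bounded by $O(1/t)$ plus $t^{-1+O(\delta)}$ times the largest of the sums
\[
\Big|\sum_{(p,p')=1}p^{-i\tau}p'^{\,i\tau'}e^{2\pi il\overline{p'}/p}\Big|,\qquad \tau,\tau'=2t+O(t^{4\delta}),\quad |l|\le t^{6\delta}.
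\]
Here $p$ and $p'$ run over subintervals of dyadic intervals at $t^{1/2+O(\delta)}$.

For $l\ne0$ the sum is $\ll t^{95/96+O(\delta)}$ by \eqref{dfi}. For $l=0$ we remove the coprimality condition by M\"obius inversion. Common divisors exceeding $t^{1/4}$ contribute $\ll t^{3/4+O(\delta)}$. For the others the sum over $p$ runs over integers larger than $t^{1/5}$, and \eqref{vin} gives $\ll t^{1-c_0/125+O(\delta)}$. Taking $\delta$ small enough completes the proof.
\end{proof}

By Lemma \ref{sharp}(b), each of $F-F_1$ and $F_1-\Psi[V_1]$ has the form $\Psi[w]$ with a weight $w$ supported in $u\le L+\Delta$. Outside two intervals of length $O(\Delta)$, this weight is negligible with all its derivatives. So Lemma \ref{upper} gives
\begin{equation}\label{reduce}
\|F-F_1\|^2\ll\Delta,\qquad\|F_1-\Psi[V_1]\|^2\ll\Delta,\qquad\|\Psi[V_1]\|^2\ll L.
\end{equation}

\subsection{Contribution of the cross term}
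We now show that the two halves of \eqref{afe} are almost orthogonal.

\begin{lem}\label{cross}
We have $\int\psi(\sigma)F_1(\sigma)^2d\sigma\ll1$.
\end{lem}
\begin{proof}
Write $V_1$ as a sum of $O(L)$ real weights whose sizes lie, up to constants, between $e^{2\Delta}$ and $te^{-2\Delta}$. Let $w_1,w_2$ be two of them, of sizes $N_1\ge N_2$. By \eqref{vk} it suffices to prove that $\int\psi\,Z[w_1]Z[w_2]\,d\sigma\ll L^{-4}$.

Lemmas \ref{sharp}(a) and \ref{upper} give $\|Z[w_i]\|\ll L^{1/2}$. By Lemma \ref{voronoi} we may replace $Z[w_1]$ by $\gamma(s)\overline{Z[w_1^*]}$, and $\|Z[w_1^*]\|\ll L^{1/2}$ as well. The weight $w_1^*$ has size $\asymp t^2/N_1\gg te^{2\Delta}$. We must therefore bound
\[
\big\langle\Psi[(w_1^*)^\sharp],\Psi[w_2^\sharp]\big\rangle.
\]
We discard three parts, in this order.
\begin{enumerate}[(i)]
\item The range $u\le\Delta$ of $w_2^\sharp$, cut off smoothly. It is negligible by Lemmas \ref{sharp}(a) and \ref{upper}.
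\item The tangential vectors in the second factor. By Lemma \ref{short} and \eqref{tang} their sum has norm $O(L^{-9/2})$, so they contribute $O(L^{-4})$.
\item The range $u\le L+\Delta$ of $(w_1^*)^\sharp$. It is negligible as in (i).
\end{enumerate}
Split what remains into $O(L^2)$ sums $\sum_{v'}\sum_vI(v,v')$, with $v'$ not tangential and with weights of sizes $N,N'$ satisfying
\[
N\gg te^\Delta,\qquad 1\le N'\ll t,\qquad NN'\ll t^2.
\]
We show that each of these sums is negligible.

By \eqref{cells} the cell of $v'$ has length $\lessapprox1/t$. So by \eqref{cellsum} a pair $(J,v')$ contributes
\begin{equation}\label{pair}
\lessapprox(1+|j-j'|)^{-B}\,t^{-1}(N/N')^{1/2}.
\end{equation}
There are $O(N')$ vectors $v'$, so the total of these bounds is $\lessapprox(NN')^{1/2}/t\ll1$. In particular the pairs with $|j-j'|>L$ are negligible.

Apply Lemma \ref{sector} with $R=\sqrt N$, $\lambda=\Delta/2$ and $\omega_0=\min_J\omega_J\asymp1/t$. Both $P$ and $H$ exceed every fixed power of $L$. Hence the pairs with $J\not\subset\mathcal B$ are negligible.

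In the remaining pairs $J\subset\mathcal B$ and $|j-j'|\le L$, so one of $\pm\alpha(v')$ is within $O^*(1/t)$ of $\mathcal B$. The set $\mathcal B$ consists of $O(t^2/(NP^4))$ arcs of total length $O(1/P)$. By \eqref{count} the number of such $v'$ is
\[
\lessapprox\min\Big(N',\frac{t^2}{NP^4}\Big)+\frac{N'}P\le\frac t{P^2}\Big(\frac{N'}N\Big)^{1/2}+\frac{N'}P.
\]
By \eqref{pair} they contribute $\lessapprox1/P$, which is negligible.
\end{proof}

\subsection{Contribution of the reflected vectors}
Let $S=\mathrm{diag}(-1,1)$ and $r=gSg^{-1}$. Reflection in our geodesic is $z\mapsto r\bar z$. Call a mirror \emph{close} if its degree $n$ and its matrix $M$, with a suitable sign, satisfy
\[
n\le L^{C_1},\qquad\|M/\sqrt n-r\|\le L^{C_1}/t.
\]
Here $C_1\ge2$ is the absolute constant produced by the next lemma. There is at most one close mirror. For if $M,M'$ belong to two of them, the integer matrix $MM'$ equals $\sqrt{nn'}\,\mathrm{Id}+O^*(1/t)$. It is therefore scalar, and $M'$ is proportional to $M^{-1}=M/n$.

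\begin{lem}\label{rigid}
Let $e^{\Delta/2}\le R\le t^{1/2}e^{-\Delta/2}$ and $\eps=L^{13}R^2/t$. Let $\mathcal M$ be the set of $v\in\PP$ with $R/2<|v|\le R$ for which some $v'\in\Lambda$ satisfies
\[
R/(2L)\le|v'|\le LR,\qquad|\det(v,v'S)|\le\eps.
\]
If $\#\mathcal M\ge R^2/L^2$, then there is a close mirror.
\end{lem}
\begin{proof}
Note that $\eps$ is negligible. Call a direction $\alpha$ \emph{rich} if three members of $\mathcal M$ have directions within $L^3/R^2$ of $\alpha$. The set $\mathcal R$ of rich directions is compact. Divide $\R/\pi\Z$ into $\asymp R^2/L^3$ equal arcs of length at most $L^3/R^2$. By \eqref{count} each arc contains $O(L^3)$ directions of $\mathcal M$, so $\gg R^2/L^5$ of the arcs contain at least three. Hence
\begin{equation}\label{rich}
|\mathcal R|\gg L^{-2}.
\end{equation}

(i) \emph{A rational approximation at each rich direction.} Let $D_\alpha\in\SL_2(\R)$ be the rotation taking the direction $\alpha$ to the first axis, followed by $\mathrm{diag}(1/R,R)$. Let $\alpha$ be rich, with vectors $v_i,v_i'$ for $i=1,2,3$. Put $x_i=v_iD_\alpha$ and $y_i=v_i'SD_\alpha$. These six vectors have length $\lessapprox1$, and their first coordinates are $\gg1/L$ in absolute value. Since $|\det(x_i,y_i)|\le\eps$,
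\[
y_i=\lambda_ix_i+O^*(\eps),\qquad|\lambda_i|^{\pm1}\lessapprox1.
\]
Put $a_1=\det(x_2,x_3)$, $a_2=\det(x_3,x_1)$ and $a_3=\det(x_1,x_2)$. Define $b_i$ in the same way from the $y_i$. These are integers of size $\lessapprox1$, and $\sum a_ix_i=\sum b_iy_i=0$. The $a_i$ are nonzero. With $\mu=\lambda_1\lambda_2\lambda_3$ we have $\lambda_ib_i/a_i=\mu+O^*(\eps)$, so the $b_i$ are nonzero too.

By the two linear relations, there is a matrix $\Theta$ with $x_i\Theta=(b_i/a_i)y_i$ for all three $i$. It satisfies
\[
\Theta=\mu\,\mathrm{Id}+O^*(\eps),\qquad\det\Theta=\frac{b_1b_2b_3}{a_1a_2a_3}>0.
\]
Since $a_3\Lambda D_\alpha\subset\Z x_1+\Z x_2$, the matrix $a_1a_2a_3\Theta$ maps $\Lambda D_\alpha$ into $\Lambda SD_\alpha$. Its determinant is the positive integer $\prod a_ib_i\lessapprox1$. Put
\[
U_\alpha=\operatorname{sgn}(\mu)(\det\Theta)^{-1/2}D_\alpha\Theta D_\alpha^{-1}.
\]
Call $U\in\SL_2(\R)$ \emph{admissible} if $\sqrt n\,\Lambda U\subset\Lambda S$ for some integer $1\le n\le L^{C_0}$. We choose the absolute constant $C_0$ so that every $U_\alpha$ is admissible. Using the Hilbert--Schmidt norm, put
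\[
\Phi_U(\alpha)=\|D_\alpha^{-1}(U-\mathrm{Id})D_\alpha\|^2.
\]
This is a trigonometric polynomial as in \eqref{tn}, and $\Phi_{U_\alpha}(\alpha)\lessapprox\eps^2$.

(ii) \emph{Uniqueness.} We claim that if $\alpha$ is rich, $U$ is admissible and $\Phi_U(\alpha)\le\eps$, then $U=U_\alpha$. Indeed
\[
\det(v_iU,v_i'S)=\det(x_iD_\alpha^{-1}UD_\alpha,y_i)=O^*(\eps^{1/2}).
\]
This number lies in $n^{-1/2}\Z$, so it vanishes. Thus $UU_\alpha^{-1}$ has three distinct eigendirections and equals $\pm\mathrm{Id}$. Its conjugate by $D_\alpha$ is near $\mathrm{Id}$, so the sign is positive.

(iii) \emph{One matrix serves all directions.} Suppose that no admissible $U$ has $\Phi_U<\eps$ everywhere. For rich $\alpha$ let $I_\alpha$ be the component of $\{\Phi_{U_\alpha}<\eps\}$ containing $\alpha$. It is an open arc on which $\Phi_{U_\alpha}$ has supremum $\eps$. By (i) and (ii), $\Phi_{U_\alpha}\lessapprox\eps^2$ on $\mathcal R\cap I_\alpha$. So \eqref{tn} gives
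\[
|\mathcal R\cap I_\alpha|\lessapprox\eps^{1/4}|I_\alpha|.
\]
A minimal finite cover of $\mathcal R$ by such arcs covers no point more than twice. Hence $|\mathcal R|\lessapprox\eps^{1/4}$, contradicting \eqref{rich}.

So some admissible $U$ has $\Phi_U<\eps$ everywhere. By (ii), $\Phi_U\lessapprox\eps^2$ on $\mathcal R$. By \eqref{tn} and \eqref{rich} this bound holds everywhere. The upper right entry of $D_\alpha^{-1}(U-\mathrm{Id})D_\alpha$ is $R^2\det(e,eU)$, where $e$ is a unit vector in direction $\alpha$. Thus $\det(e,eU)\lessapprox\eps/R^2\lessapprox1/t$ for all unit vectors $e$. This says that $U$ is within $O^*(1/t)$ of a scalar. As $U$ has determinant $1$ and trace near $2$, we get $U=\mathrm{Id}+O^*(1/t)$.

Finally, $M=\sqrt n\,gUSg^{-1}$ is an integer matrix of determinant $-n$, and $M/\sqrt n=r+O^*(1/t)$. Its trace is an integer of size $O^*(1/t)$, hence $0$. Dividing $M$ by the greatest common divisor of its entries gives the matrix of a close mirror, provided $C_1$ is large enough.
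\end{proof}

\begin{lem}\label{mainterm}
Put $\tilde b(\sigma)=\beta_n(t)J_0(2t\,d(z(\sigma),\mm))$ if there is a close mirror $\mm$, of degree $n$, and $\tilde b=0$ otherwise. Then
\[
\|\Psi[V_1]\|^2=\frac3\pi L\int\psi(\sigma)\big(1+\tilde b(\sigma)\big)d\sigma+O(\Delta).
\]
\end{lem}
\begin{proof}
The left side is $\sum I(v,v')$ with $w=\tilde w=V_1$. Only vectors with $e^{2\Delta}\ll|v|^2\ll te^{-2\Delta}$ occur. The number of $v\in\PP$ with $Q_\sigma(v)\le N$ is $3N/\pi+O(\sqrt N\log N)$. So the terms $v=v'$ give $\frac3\pi L\int\psi+O(\Delta)$.

Consider the terms $v\ne v'$. By \eqref{kernel}, Lemma \ref{short} and \eqref{tang}, the sum of $|I(v,v')|$ is $O(1)$ over the pairs that contain a tangential vector or have $t|\kappa-\kappa'|>L$. For the other pairs,
\[
|\sin(\alpha-\alpha')|+|\sin(\alpha+\alpha')|\ge|\sin2\alpha|\gg L^{-10}.
\]
So by \eqref{sines} one of these two sines is $O(L^{11}/t)$. It is not the first, since our directions are separated by $\gg e^{2\Delta}/t$. Hence $\sin(\alpha+\alpha')\ll L^{11}/t$, that is,
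\begin{equation}\label{match}
\det(v,v'S)\ll L^{11}|v||v'|/t.
\end{equation}
By the same separation, each $v$ has at most one such partner $v'$. The pairs with $|v'|/|v|\notin[1/L,L]$ therefore contribute $\ll L^{-1}\sum|v|^{-2}\ll1$.

Suppose that there is no close mirror. By Lemma \ref{rigid}, fewer than $R^2/L^2$ of the remaining pairs have $R/2<|v|\le R$. Each contributes $O(L/R^2)$. Summing over $O(L)$ dyadic values of $R$ gives $O(1)$, and the lemma follows in this case.

Now suppose that there is a close mirror, with matrix $M$. Then $U=n^{-1/2}g^{-1}MgS$ equals $\mathrm{Id}+O^*(1/t)$. For a pair satisfying \eqref{match}, the number $\det(vU,v'S)\in n^{-1/2}\Z$ is negligible, hence zero. This means that $v'=v^M$, where for $v=(a,b)g$ we put
\[
v^M=k^{-1}(a,b)Mg
\]
and $k=k(v)$ is the greatest common divisor of the entries of $(a,b)M$. The map $v\mapsto v^M$ is an involution of $\PP$ with at most two fixed points. All the discarded pairs were estimated in absolute value. So the terms $v\ne v'$ add up to $\sum_vI(v,v^M)+O(1)$.

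The Smith normal form of $M$ is $\mathrm{diag}(1,n)$. So in suitable coordinates on $\Z^2$ we have $k=(a,n)$, and $k$ depends only on the class of $v$ in $\mathbb P^1(\Z/n\Z)$. For $n=p^m$, the number of classes with $k=p^j$ is $p^m$ if $j=0$, is $p^{m-j}(1-1/p)$ if $0<j<m$, and is $1$ if $j=m$. Comparing with \eqref{beta} and using the Chinese remainder theorem, we get
\begin{equation}\label{average}
\frac1{\#\mathbb P^1(\Z/n\Z)}\sum_{\mathbb P^1(\Z/n\Z)}\Big(\frac{k^2}n\Big)^{\bar s}=\beta_n(t).
\end{equation}

Fix $z=z(\sigma)$. Put $z^*=M\bar z$ and $\rho=d(z,z^*)=2d(z,\mm)\lessapprox1/t$. A direct calculation gives $Q_z(v^M)=(n/k^2)Q_{z^*}(v)$. In particular $\log Q_z(v^M)=\log Q_z(v)+O(\log L)$. Thus $V_1$ takes the same value at these two points unless both lie in one of two intervals of length $O(\Delta)$. Since $2/(|v||v^M|)\le|v|^{-2}+|v^M|^{-2}$, we may replace one value by the other at a total cost of $O(\Delta)$. It remains to evaluate
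\begin{equation}\label{refl}
\sum_{v\in\PP}\frac{V_1(\log Q_z(v))^2}{Q_z(v)}\Big(\frac{k^2}n\Big)^{\bar s}\Big(\frac{Q_{z^*}(v)}{Q_z(v)}\Big)^{-\bar s}.
\end{equation}

Choose coordinates in which $Q_z$ is the standard form and $Q_{z^*}$ is diagonal. If $\vartheta$ is the direction of $v$ in these coordinates, then $Q_{z^*}/Q_z=\cosh\rho+\sinh\rho\cos2\vartheta$. The last factor of \eqref{refl} has total variation $\lessapprox1$ in $\vartheta$, and it equals $e^{it\rho\cos2\vartheta}+O^*(1/t)$. Its mean over $\vartheta$ is therefore $J_0(t\rho)+O^*(1/t)$.

Count the $v\in\PP$ with $Q_z(v)\le N$, with $\vartheta$ in an arc of length $\omega$, and with a given class in $\mathbb P^1(\Z/n\Z)$. Counting lattice points in a sector and using M\"obius inversion, we find that their number is
\[
\frac{3\omega N}{\pi^2\,\#\mathbb P^1(\Z/n\Z)}+O\big(n^{O(1)}\sqrt N\log N\big).
\]
Here $n\lessapprox1$, and only $N\ge e^{2\Delta}$ occurs. By partial summation and \eqref{average}, the sum \eqref{refl} equals
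\[
\frac3\pi\,\beta_n(t)J_0(t\rho)\int V_1(u)^2du+o(1).
\]
By \eqref{average} we also have $|\beta_n(t)|\le\beta_n(0)$. Moreover $\beta_{p^a}(0)=p^{-a/2}\big(1+a\frac{p-1}{p+1}\big)$, which decreases with $a$. Hence
\begin{equation}\label{betabound}
\beta_n(t)\ll n^{-1/3},\qquad|\beta_n(t)|\le2\sqrt2/3\quad\text{for }n>1.
\end{equation}
Since $\int V_1^2=L+O(\Delta)$, integrating against $\psi$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{afe}, \eqref{reduce} and Lemma \ref{cross},
\begin{align*}
\|E(z(\cdot),s)\|^2&=2\|F_1\|^2+2\Re\Big(\bar\phi\int\psi F_1^2\,d\sigma\Big)+O(\sqrt{L\Delta})\\
&=2\|\Psi[V_1]\|^2+O(L^{19/20}).
\end{align*}
Lemma \ref{mainterm} now gives the theorem with $\tilde b$ in place of $b$.

To compare the two, write $g^{-1}Mg/\sqrt n=\left(\begin{smallmatrix}m_1&m_2\\ m_3&-m_1\end{smallmatrix}\right)$ for a mirror $\mm$ with matrix $M$. Then $m_1^2+m_2m_3=1$, and $g^{-1}\mm$ has the equation $m_3|z|^2-2m_1\Re z-m_2=0$. Therefore
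\[
\sinh d(z(\sigma),\mm)=\tfrac12|m_3e^\sigma-m_2e^{-\sigma}|.
\]
It follows that the three quantities
\[
\max_{|\sigma|\le1}d(z(\sigma),\mm),\qquad|m_2|+|m_3|,\qquad\min_\pm\|\pm M/\sqrt n-r\|
\]
are comparable when one of them is small. So a mirror satisfying \eqref{near} is close. It is thus unique, and in that case $b=\tilde b$.

Suppose instead that a close mirror violates \eqref{near}. If $n>L$, then $\beta_n(t)\ll L^{-1/3}$ by \eqref{betabound}. Otherwise $t(|m_2|+|m_3|)\gg L$. Since $J_0(x)\ll x^{-1/2}$, we then have
\[
\int_{-1}^1|\tilde b(\sigma)|\,d\sigma\ll\int_{-1}^1\big(t|m_3e^\sigma-m_2e^{-\sigma}|\big)^{-1/2}d\sigma\ll L^{-1/2}.
\]
In both cases the term with $\tilde b$ is absorbed in the error.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fixed}]
Cut $I$ into short pieces, and approximate their indicator functions from above and below by smooth functions. It then suffices to determine $b$ for a fixed $g$.

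If $\mathcal G$ is a mirror, it satisfies \eqref{near} for large $t$, so $b=\beta_n(t)$. We have $\beta_1=1$. For $n>1$, \eqref{average} shows that $\beta_n(t)$ is a finite sum of exponentials in which $n^{it}$ has a nonzero coefficient. So it has no limit.

Suppose that $\mathcal G$ is not a mirror. Only finitely many mirrors of bounded degree meet a given compact set, and each of them violates \eqref{near} for large $t$. Hence the degree of the mirror in \eqref{near}, when it exists, tends to infinity. By \eqref{betabound}, $b\to0$ uniformly.
\end{proof}

\begin{proof}[Proof of Corollary \ref{order}]
By \eqref{betabound} and the inequality $-1/2<J_0\le1$, we always have
\[
1-2\sqrt2/3\le1+b(\sigma)\le2.
\]
We may assume $\ell_0\le1$. Apply Theorem \ref{main} to a fixed smooth majorant, and to a fixed nonzero nonnegative smooth minorant, of the indicator function of $[-\ell_0/2,\ell_0/2]$.
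\end{proof}

\end{document}
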